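\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathfrak d}
\newcommand{\tY}{\widetilde Y}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Coin}{\textsc{Coin}}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Linearizing Nonlinear Panel Data Models\\ with Interactive Fixed Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Inference in nonlinear panel data models with interactive fixed effects typically relies on bias corrections that require strong factors and comparable panel dimensions. This paper shows that the nonlinear model can be converted into the linear one. We construct a randomized transformation of a logit, probit, or other analytic single-index panel. Its output is within total variation distance $C(1/\sigma+1/N)$ of a linear panel with the same slope, the same interactive effects, and i.i.d.\ errors of known scale $\sigma$. The factors may be arbitrarily weak, only an upper bound on their number is used, and $T$ need only exceed a multiple of $\log N$. Every estimator, test, and confidence set for the linear model therefore carries over. We show that the condition on $T$ is necessary and that the dependence on $\sigma$ is optimal up to $\log^2\sigma$. As applications, we obtain uniformly valid confidence sets of diameter $O((NT)^{-1/2})$ for slopes and average partial effects, and a test for the number of factors.
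\end{abstract}

\section{Introduction}

Economic agents differ in ways that researchers do not observe, and they react differently to the same aggregate shocks. Interactive fixed effects capture both features through a low-rank matrix of unit-by-period effects, whose relation to the covariates is left unrestricted.

For linear models, the theory that began with Pesaran (2006) and Bai (2009) is now extensive. It covers an unknown number of factors (Moon and Weidner, 2015) and factors too weak to be detected (Zhu, 2019; Armstrong, Weidner and Zeleneev, 2022). With strictly exogenous covariates, strong factors, and i.i.d.\ errors, least squares does not even need a bias correction.

Much less is known when outcomes are discrete. Chen, Fern\'andez-Val and Weidner (2021) show that the maximum likelihood estimator has an incidental parameter bias, and they correct it. Xu, Miao, Dhaene and Beyhum (2026) use the parametric bootstrap for the same purpose. Both papers let $N$ and $T$ grow in proportion and assume a known number of strong factors. Each new parameter of interest requires its own expansion. This leaves a basic question open. Is the nonlinear model intrinsically harder, or can everything that is possible in the linear model also be done in the nonlinear one?

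We show that the latter holds, up to a constant factor in the noise level. Take a logit panel,
\[
Y_{it}=\mathbf 1\{X_{it}'\beta+\alpha_i'\gamma_t+u_{it}>0\}.
\]
From the binary data alone, we generate a new $N\times T$ panel whose joint distribution is within $C(1/\sigma+1/N)$, in total variation, of that of
\[
\tY_{it}=X_{it}'\beta+\alpha_i'\gamma_t+\sigma\varepsilon_{it},\qquad \varepsilon_{it}\ \text{i.i.d.\ logistic}.
\]
Here $\sigma$ is a large constant chosen by the researcher. In effect, the latent utilities are recovered with more noise. The result holds for every analytic link, uniformly over the strength of the factors, whenever $N\ge T\ge C\log N$. For fixed $\sigma$ it fails when $T$ is below a small multiple of $\log N$.

Since the approximation is in total variation, it applies to all inference problems at once. Any procedure for the linear model can be run on the new panel and keeps its size, power, or coverage up to the stated error. The error distribution is known, so critical values can often be simulated without estimating any effects. We illustrate this for slopes, average partial effects (APEs), and the number of factors. The price is a loss of efficiency by a constant factor, which we have not tried to make small.
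\\[0.5em]
\noindent\textbf{Related literature}

\noindent
The paper contributes to the large-$T$ analysis of the incidental parameter problem (Hahn and Newey, 2004; Dhaene and Jochmans, 2015; Fern\'andez-Val and Weidner, 2016; Higgins and Jochmans, 2024). Bonhomme, Jochmans and Weidner (2024) construct moments that are orthogonal to any fixed order $q$, which allows $N=o(T^q)$ with individual effects. Dhaene and Weidner (2023) and Beyhum, Dhaene, Pakel and Weidner (2026) study corrections of infinite order. These methods correct a given estimator or moment condition, whereas we correct the distribution of the data.

We also contribute to the literature on nonlinear factor models. In addition to the papers above, it includes Gao, Liu, Peng and Yan (2023) on heterogeneous slopes and Zeleneev and Zhang (2025) on computation. We are not aware of an earlier reduction of these models to the linear one.

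Finally, our result is a comparison of experiments in the sense of Le Cam (1964). Its closest precedent is Grama and Nussbaum (1998), who, following Brown and Low (1996) and Nussbaum (1996), reduce nonparametric generalized linear models to Gaussian regression. We borrow their device of localizing with a pilot estimate. That device needs a pilot error below the inverse fourth root of the sample size, which estimated unit effects do not attain when $N\ge T$. Reductions that inflate the noise appear in Brennan, Bresler and Huleihel (2018) and Lou, Bresler and Pananjady (2024). Our main tool is the Bernoulli factory of Keane and O'Brien (1994), in the fast version of Nacu and Peres (2005), which requires i.i.d.\ coins. The new step is to run it on heterogeneous observations that only approximately follow a low-dimensional model, with an error of second order in the approximation.

\section{Methodology}

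\subsection{Model setup}

The covariates $X_{it}\in\R^{d_x}$ and the effects are treated as fixed. The outcomes are independent across $i\le N$ and $t\le T$, with
\begin{equation}\label{model}
\PP(Y_{it}=1)=1-\PP(Y_{it}=0)=F(Z_{it}),\qquad Z_{it}=X_{it}'\beta+\Gamma_{it}.
\end{equation}
The link $F$ is known, and $\Gamma=(\alpha_i'\gamma_t)$ has rank at most $r$. Other single-index models are covered by passing to an indicator. For example, if $Y_{it}$ is Poisson with mean $e^{Z_{it}}$, then $\mathbf 1\{Y_{it}>0\}$ satisfies \eqref{model} with $F(z)=1-\exp(-e^z)$. Our assumptions are symmetric in units and periods, so we take $N\ge T\ge2$.

We write $X\cdot b$ for the matrix $(X_{it}'b)$, and $M_i$ for the $i$th row of a matrix $M$. The Euclidean norm is $|\cdot|$. The operator, Frobenius, and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$, and $s_k(\cdot)$ is the $k$th largest singular value. For $x\in\R^T$ we put $\|x\|_p=(T^{-1}\sum_t|x_t|^p)^{1/p}$. A \emph{sign} is a random variable with values $\pm1$.

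\subsection{Linearization}

The target is the linear model
\begin{equation}\label{linear}
\tY_{it}=X_{it}'\beta+\Gamma_{it}+\sigma\varepsilon_{it},\qquad \varepsilon_{it}\ \text{i.i.d.\ standard logistic}.
\end{equation}
A \emph{transformation} $\mathcal K$ maps $Y$, $X$, and independent random numbers to an $N\times T$ array. It may not use $\beta$ or $\Gamma$. For a parameter space $\Theta$, Le Cam's deficiency is
\[
\dd(\sigma)=\inf_{\mathcal K}\ \sup_{(\beta,\Gamma)\in\Theta}\ d_{\rm TV}\bigl(\text{law of }\mathcal K(Y),\ \text{law of }\tY\text{ in \eqref{linear}}\bigr).
\]

\subsection{Outline of the construction}

We first explain the idea informally. Given a guess $\zeta$ of $Z_{it}$, the working outcome
\begin{equation}\label{newton}
\zeta+\{Y_{it}-F(\zeta)\}/F'(\zeta)
\end{equation}
has mean $Z_{it}+O((\zeta-Z_{it})^2)$. If $\zeta$ is an estimate, its error is of order $T^{-1/2}$, and the squared biases sum to about $N/T$. Noise of a fixed scale cannot hide this when $N\gg T$.

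However, a random draw whose distribution depends on $\zeta$ can be made without knowing $\zeta$. A Bernoulli factory turns tosses of a coin with unknown mean $s$ into one toss with mean $g(s)$, exactly, at bounded expected cost. We feed such a factory with other observations on unit $i$. This lets us act as if \eqref{newton} were evaluated at the unit's true loadings.

Those observations are not identically distributed. We arrange them in blocks that are nearly alike and remove the remaining differences by occasional recursive calls to the factory. The corrections are orthogonal in the sense of Neyman (1959), so that errors in the estimated slope and factors matter only to second order. The slope and factors are common to all units. Even with weak factors, their contribution to the index error can be reduced to $(NT)^{-1/4}$. The squared biases then sum to a constant, and noise of scale $\sigma$ hides them up to $O(1/\sigma)$.

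\section{Asymptotic theory}

Fix $r\ge1$ and $B\ge4$. Constants $c,C>0$ may change from line to line. They depend only on $F$, $B$, $r$, $d_x$, and the width $\omega$ introduced below.

\begin{assumption}[Link]\label{a1}
$F:\R\to(0,1)$ is real analytic and $F'>0$.
\end{assumption}

\begin{assumption}[Non-collinearity]\label{a2}
$|X_{it}|\le B$, and $\|X\cdot\delta-M\|_F^2\ge NT|\delta|^2/B$ for all $\delta\in\R^{d_x}$ and all $M$ with $\rank M\le2r$.
\end{assumption}

\begin{assumption}[Parameter space]\label{a3}
$\Theta$ consists of all $(\beta,\Gamma)$ such that $|\beta|\le B$, $|\Gamma_{it}|\le B$, $\rank\Gamma\le r$, and
\[
\max_iu_i^2\le B|u|^2/N,\qquad \max_tv_t^2\le B|v|^2/T
\]
for every $u$ in the column space and every $v$ in the row space of $\Gamma$.
\end{assumption}

Assumption \ref{a2} is a version of the usual identification condition. Assumption \ref{a3} holds for bounded loadings and factors that satisfy the strong factor condition. It continues to hold when each factor is multiplied by an arbitrary number in $[0,1]$, so it puts no lower bound on factor strength. It only rules out factors that are concentrated on a few units or periods.

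\begin{theorem}[Linearization]\label{main}
Suppose Assumptions \ref{a1}--\ref{a3} hold. There are constants $\sigma_0$ and $C$ such that, whenever $N\ge T\ge C\log N$ and $\sigma\ge\sigma_0$,
\[
\dd(\sigma)\le C\Bigl(\frac1\sigma+\frac1N\Bigr).
\]
The transformation of Section \ref{impl} achieves this bound.
\end{theorem}

Theorem \ref{main} is a special case of a result that allows any weakly informative analytic target. Let $L=L(B,r)$ be the constant defined in Appendix \ref{appC}. Fix $\omega>0$ and put $\cD=\{z\in\mathbb C:|\mathrm{Re}\,z|<L,\ |\mathrm{Im}\,z|<\omega\}$. Call a function \emph{admissible} on a domain if it is holomorphic, bounded by one, and real at real arguments. A \emph{$\lambda$-target} consists of independent variables $\tY_{it}$ with densities
\begin{equation}\label{target}
1+\lambda h_{it}(y,Z_{it})
\end{equation}
with respect to known probability measures $Q_{it}$. The known functions $h_{it}(y,\cdot)$ must be admissible on $\cD$ and satisfy $\int h_{it}(y,z)\,Q_{it}(dy)=0$.

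\begin{theorem}[General targets]\label{general}
Suppose Assumptions \ref{a1}--\ref{a3} hold. There are constants $\lambda_0>0$ and $C$ with the following property. If $N\ge T\ge C\log N$ and $\lambda\le\lambda_0$, then for every $\lambda$-target the output of the transformation of Section \ref{impl} is within $C(\lambda+1/N)$ of that target in total variation, uniformly over $\Theta$.
\end{theorem}

In particular, the errors in \eqref{linear} can be taken to be Gaussian if $\sigma\ge C\sqrt{\log N}$. The bound is then $C(\sqrt{\log N}/\sigma+1/N)$; see Appendix \ref{appA}. The next result shows that Theorem \ref{main} is close to the best possible.

\begin{theorem}[Lower bounds]\label{lower}
Suppose Assumptions \ref{a1} and \ref{a3} hold.
\begin{itemize}
\item[(i)] For all $N$, $T$, and $\sigma\ge1$, $\ \dd(\sigma)\ge\frac12-(C\sigma)^{2T+2}/N$.
\item[(ii)] If $r\ge2$ and $\sigma$ is large enough, then $\liminf_{N,T\to\infty}\dd(\sigma)\ge c/(\sigma\log^2\sigma)$.
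\end{itemize}
\end{theorem}

By part (i), linearization at a fixed noise level requires $T$ to be at least of order $\log N$. The restriction on concentrated factors cannot simply be dropped either. Choose $z_\pm$ and $z_0$ with $F(z_+)+F(z_-)=2F(z_0)$ and $z_++z_-\ne2z_0$. Let $\beta=0$ and let only the first row of $\Gamma$ be nonzero. Filling that row with $z_0$, or with independent fair choices of $z_\pm$, gives the same distribution of $Y$. In \eqref{linear}, the row mean separates the two cases as $T\to\infty$.

\begin{corollary}[Transfer of inference]\label{transfer}
Under the conditions of Theorem \ref{main}, take any procedure for model \eqref{linear} and any loss with values in $[0,1]$. At every point of $\Theta$, the risk of the procedure applied to $\mathcal K(Y)$ is within $C(1/\sigma+1/N)$ of its risk in \eqref{linear}. For the logit link, the minimax risks over any subset of $\Theta$ satisfy
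\[
\mathcal R_{\rm linear}(1)\ \le\ \mathcal R_{\rm logit}\ \le\ \mathcal R_{\rm linear}(\sigma)+C(1/\sigma+1/N).
\]
\end{corollary}

The first inequality holds because thresholding \eqref{linear} with $\sigma=1$ gives the logit model. The rest is immediate from Theorem \ref{main}.

For concrete applications we assume that the covariates have idiosyncratic variation:
\begin{equation}\label{nuc}
\|X\cdot\delta\|_*\ge T\sqrt N\,|\delta|/B\qquad\text{for all }\delta .
\end{equation}
For suitable $B$, this holds with probability approaching one if $X_{it}$ is an arbitrary bounded array plus bounded i.i.d.\ noise with nonsingular covariance.

\begin{corollary}[Slopes, APEs, and the number of factors]\label{appl}
Suppose Assumptions \ref{a1}--\ref{a3} and \eqref{nuc} hold. For each $\alpha\in(0,1)$ there is a constant $C_\alpha$ such that the following hold uniformly over $\Theta$ when $N\ge T\ge C_\alpha\log N$.
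\begin{itemize}
\item[(i)] There is a confidence set for $\beta$ with coverage at least $1-\alpha$ and diameter at most $C_\alpha/\sqrt{NT}$.
\item[(ii)] The same is true for the APE $\Delta=\beta\,(NT)^{-1}\sum_{i,t}F'(Z_{it})$.
\item[(iii)] For $0\le k<r$, there is a level-$\alpha$ test of $\rank\Gamma\le k$ with power at least $1-\alpha$ whenever $s_{k+1}(\Gamma)\ge C_\alpha(NT)^{1/4}$.
\end{itemize}
\end{corollary}

The rate in (i) is the best possible even when $\Gamma$ is known. For comparison with (iii), a strong factor has a singular value of order $(NT)^{1/2}$.

\section{Implementation}\label{impl}

Let $B_1=B^2+B+2\sqrt{rB}$. A \emph{pilot} is a pair $(b,V)$ with $|b|\le B$ and $V\in\R^{T\times d}$, $d\le r$, where the rows of $V$ satisfy $|v_t|\le B_1$ and $V'V/T\succeq I/2$. It estimates the slope and the factors, but not the loadings. Its error is
\[
a(b,V)=\max_{i\le N}\ \min_{\theta\in\R^d}\|(Z-X\cdot b)_i-V\theta\|_4 .
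\]
Let $c_0$, $\pi_0$, and $a_0$ be the constants of Proposition \ref{row}. Put $\pi=\min(\pi_0/2,1/4)$ and $\lambda_0=\pi c_0/4$.

\paragraph{Row transformation.} The inputs are a unit $i$, a pilot, a $\lambda$-target, and disjoint sets $\cA$ and $\cO$ of auxiliary and output periods. We suppress $i$.
\begin{enumerate}
\item For each $t$, draw two candidates $y_t^+$ and $y_t^-$ independently from $Q_t$. Put $g_t=\{h_t(y_t^+,\cdot)-h_t(y_t^-,\cdot)\}/2$.
\item Apply Proposition \ref{row} with offsets $o_t=X_{it}'b$. This gives signs $S_t$, $t\in\cO$, with means close to $c_0g_t(Z_{it})$.
\item For $t\in\cO$, set $U_t=S_t$ with probability $2\lambda/(\pi c_0)$. In all other cases let $U_t$ be a fair sign. Return $y_t^{U_t}$ for $t=1,\dots,T$.
\end{enumerate}

\paragraph{Algorithm 1 (Transformation of the panel).}
\begin{enumerate}
\item Label the cells $(i,t)$ independently: $\cA^1$ or $\cA^2$ with probability $1/4$ each, $\cO^1$ or $\cO^2$ with probability $\pi$ each, and unused otherwise. Draw disjoint random groups of units $I_0,\dots,I_K$, with the sizes given in Appendix \ref{appB}.
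\item Compute an initial pilot from the $\cA^1$ cells of $I_0$ (Lemma \ref{init}).
\item For $k=1,\dots,K$, transform the rows in $I_k$ to a bounded linear target, using $(\cA^1,\cO^1)$ and the current pilot. Update the pilot by least squares and principal components (Lemma \ref{update}).
\item Transform all $N$ rows to the desired target, using $(\cA^2,\cO^2)$ and the final pilot.
\end{enumerate}
If a requirement of some step fails, that step returns an arbitrary value. We call Steps 1--3 \emph{stage one}. The pilot solves non-convex least squares problems, and we make no claim about its computational cost.

\section{Conclusion}

A nonlinear panel with interactive fixed effects can simulate a linear panel with the same parameters and a constant noise level. This holds for factors of any strength, and the number of periods needed is exactly of order $\log N$. Rates and uniform inference results established for the linear model are therefore available for logit, probit, and count models without a separate bias analysis.

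The result concerns what the data can reveal. Our constants are large, and we do not propose the algorithm as a replacement for likelihood methods in small panels. The analysis also assumes a bounded index, a bounded number of factors, and strictly exogenous covariates. Reducing the constants and allowing for feedback remain open problems.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Adamczak, R., Litvak, A., Pajor, A., and Tomczak-Jaegermann, N. (2011). Sharp bounds on the rate of convergence of the empirical covariance matrix. \emph{Comptes Rendus Math\'ematique} 349.

Armstrong, T., Weidner, M., and Zeleneev, A. (2022). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639.

Bai, J. (2009). Panel data models with interactive fixed effects. \emph{Econometrica} 77.

Beyhum, J., Dhaene, G., Pakel, C., and Weidner, M. (2026). Approximate operator inversion for average effects in nonlinear panel models. arXiv:2605.05037.

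Bonhomme, S., Jochmans, K., and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.

Brennan, M., Bresler, G., and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. \emph{Conference on Learning Theory}.

Brown, L. and Low, M. (1996). Asymptotic equivalence of nonparametric regression and white noise. \emph{Annals of Statistics} 24.

Cai, T. and Low, M. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Annals of Statistics} 39.

Chen, M., Fern\'andez-Val, I., and Weidner, M. (2021). Nonlinear factor models for network and panel data. \emph{Journal of Econometrics} 220.

Dhaene, G. and Jochmans, K. (2015). Split-panel jackknife estimation of fixed-effect models. \emph{Review of Economic Studies} 82.

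Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. \emph{SERIEs} 14.

Fern\'andez-Val, I. and Weidner, M. (2016). Individual and time effects in nonlinear panel models with large $N$, $T$. \emph{Journal of Econometrics} 192.

Gao, J., Liu, F., Peng, B., and Yan, Y. (2023). Binary response models for heterogeneous panel data with interactive fixed effects. \emph{Journal of Econometrics} 235.

Grama, I. and Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. \emph{Probability Theory and Related Fields} 111.

Hahn, J. and Newey, W. (2004). Jackknife and analytical bias reduction for nonlinear panel models. \emph{Econometrica} 72.

Higgins, A. and Jochmans, K. (2024). Bootstrap inference for fixed-effect models. \emph{Econometrica} 92.

Keane, M. and O'Brien, G. (1994). A Bernoulli factory. \emph{ACM Transactions on Modeling and Computer Simulation} 4.

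Le Cam, L. (1964). Sufficiency and approximate sufficiency. \emph{Annals of Mathematical Statistics} 35.

Lou, M., Bresler, G., and Pananjady, A. (2024). Computationally efficient reductions between some statistical models. arXiv:2402.07717.

Moon, H. R. and Weidner, M. (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. \emph{Econometrica} 83.

Nacu, \c S. and Peres, Y. (2005). Fast simulation of new coins from old. \emph{Annals of Applied Probability} 15.

Neyman, J. (1959). Optimal asymptotic tests of composite statistical hypotheses. In \emph{Probability and Statistics: The Harald Cram\'er Volume}.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Annals of Statistics} 24.

Pesaran, M. H. (2006). Estimation and inference in large heterogeneous panels with a multifactor error structure. \emph{Econometrica} 74.

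Vershynin, R. (2011). Spectral norm of products of random and deterministic matrices. \emph{Probability Theory and Related Fields} 150.

Xu, H., Miao, W., Dhaene, G., and Beyhum, J. (2026). Bootstrap inference in nonlinear panel data models with interactive fixed effects. arXiv:2604.26826.

Zeleneev, A. and Zhang, W. (2025). Tractable estimation of nonlinear panels with interactive fixed effects. arXiv:2511.15427.

Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? arXiv:1910.10382.
\par}

\appendix
\section*{Appendix}
Appendix \ref{appA} derives the results of the main text from two propositions. Proposition \ref{pilot}, in Appendix \ref{appB}, bounds the error of the pilot. Proposition \ref{row}, in Appendix \ref{appC}, treats a single unit and does not depend on the rest of the paper. By enlarging $C$ in the condition $T\ge C\log N$, we may assume in the upper bounds that $T$ is large and that each term $Ne^{-cT}$ is at most $N^{-2}$.

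\section{Proofs of the main results}\label{appA}

\begin{proof}[Proof of Theorem \ref{general}]
Consider first an \emph{ideal} version of Step 4, in which the $S_{it}$ are independent with means $c_0g_{it}(Z_{it})$, given the labels and candidates. After averaging over the labels, the $U_{it}$ are independent with means $2\lambda g_{it}(Z_{it})$, given the candidates. By symmetry of the two candidates, the output in a cell has $Q_{it}$-density
\[
\int\bigl[1+\lambda\{h_{it}(y,Z_{it})-h_{it}(y',Z_{it})\}\bigr]Q_{it}(dy')=1+\lambda h_{it}(y,Z_{it}).
\]
So the ideal output has exactly the target distribution.

Let $\mathcal E$ be the event in Proposition \ref{pilot}. By Hoeffding's inequality and Assumption \ref{a3}, with probability $1-CNe^{-cT}$ every unit satisfies $|\cO_i^2|\le\pi_0T$ and
\[
T^{-1}\sum_{t\in\cA_i^2}\gamma_t^2\ge\|\gamma\|_2^2/5\qquad\text{for all $\gamma$ in the row space of }\Gamma .
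\]
On $\mathcal E$, this and \eqref{close} give $T^{-1}\sum_{t\in\cA^2_i}v_tv_t'\succeq I/10$.

Condition on stage one, which includes all labels, and on the candidates, and suppose that these events hold. The outcomes in $\cA^2\cup\cO^2$ have not been read and keep their distribution. Proposition \ref{row} therefore applies independently to all units, with residuals $e_i$ satisfying $\|e_i\|_4\le a=a(b,V)$. Replacing the signs $S_{it}$ by $S_{it}^*$ costs $CNe^{-cT}$ in total variation.

After this replacement, the mean of $U_{it}$ given the past differs from its ideal value by at most $C\lambda(e_{it}^2+\|e_i\|_2^2)$. The ideal value lies in $[-1/2,1/2]$. By the chain rule, the Kullback--Leibler divergence from the ideal conditional distribution is at most
\[
C\lambda^2\sum_{i,t}(e_{it}^2+\|e_i\|_2^2)^2\le C\lambda^2NTa^4 .
\]
Apply Pinsker's inequality and remove the conditioning. The total variation distance is at most $C\lambda\{NT\,\E(a^4\mathbf 1_{\mathcal E})\}^{1/2}+C/N\le C(\lambda+1/N)$.
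\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\omega=1$ and let $Q_{it}$ be the law of $\sigma\varepsilon_{it}$. The density of $z+\sigma\varepsilon_{it}$ with respect to $Q_{it}$ is
\[
\Bigl\{\cosh\frac z{2\sigma}-\tanh\frac y{2\sigma}\,\sinh\frac z{2\sigma}\Bigr\}^{-2}.
\]
For large $\sigma$ this is holomorphic on $\cD$ and within $C/\sigma$ of one, uniformly in $y$. Hence \eqref{linear} is a $\lambda$-target with $\lambda=C/\sigma$.

For the Gaussian variant, let $Q$ be $\mathcal N(0,\sigma^2)$ conditioned on $|y|\le\sigma\sqrt{20\log N}$. Put $q(y,z)=\exp\{(yz-z^2/2)/\sigma^2\}$ and $\lambda h=q-\int q\,dQ$. Then $\lambda=C\sqrt{\log N}/\sigma$ suffices, and \eqref{target} is within $CN^{-4}$ of $\mathcal N(Z_{it},\sigma^2)$ in each cell.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For any two priors on $\Theta$, $2\dd(\sigma)$ is at least the total variation distance between the two mixtures of $\tY$, minus that between the two mixtures of $Y$. We take $\beta=0$ and use priors with matching moments, as in Cai and Low (2011).

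(i) By counting dimensions, there is a polynomial $q$ of degree at most $T+1$ with $\max_{[1,2]}|q|=1$ that is orthogonal in $L^2[1,2]$ to $1,F,\dots,F^T$. Let $\Gamma_{it}=\alpha_i$, with $\alpha_i$ i.i.d.\ on $[1,2]$ with density $1+q$ or $1-q$. Both priors are supported on $\Theta$. They give the same law of $Y$, because the likelihood of a row is a polynomial of degree at most $T$ in $F(\alpha_i)$.

Under the two priors, $\E q(\alpha_i)=\pm\int q^2$. Markov's inequality $|q'|\le2(T+1)^2$ gives $\int q^2\ge c/T^2$. In \eqref{linear}, the product $\tY_{i1}\cdots\tY_{ik}$ is unbiased for $\alpha_i^k$ when $k\le T$, and $\{\tY_{i1}^2-\mathrm{Var}(\sigma\varepsilon_{i1})\}\tY_{i2}\cdots\tY_{iT}$ is unbiased for $\alpha_i^{T+1}$. The coefficients of $q$ are at most $C^T$ in absolute value. So $q(\alpha_i)$ has an unbiased estimator with second moment at most $(C\sigma)^{2T+2}$. By Chebyshev's inequality, the sign of its average over $i$ identifies the prior with error probability at most $(C\sigma)^{2T+2}/N$.

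(ii) Since $F$ is analytic and not affine, there is $z_0\in(-1,1)$ with $F''(z_0)\ne0$. Put $p=F(z_0)$. For $x\in[0,1/4]$ and independent fair signs $u_i,v_t$, let
\[
\Gamma_{it}=F^{-1}\bigl(p+\sqrt{xp(1-p)}\,(NT)^{-1/4}u_iv_t\bigr).
\]
This matrix is a combination of $\mathbf 1\mathbf 1'$ and $uv'$, so $(0,\Gamma)\in\Theta$ with probability tending to one.

By Markov's inequality for polynomials, the uniform distance on $[0,1/4]$ from $x$ to the span of $1,x^2,\dots,x^J$ is at least $1/(8J^2)$. By the Hahn--Banach theorem, there are two distributions for $x$ with equal moments of orders $2,\dots,J$ whose means differ by at least $1/(4J^2)$.

Let $\xi_{it}=(Y_{it}-p)/\sqrt{p(1-p)}$. Given $x$, the likelihood ratio of $Y$ with respect to i.i.d.\ Bernoulli$(p)$ outcomes is
\[
\sum_Hx^{|H|/2}(NT)^{-|H|/4}\prod_{(i,t)\in H}\xi_{it}.
\]
The sum is over bipartite graphs $H$ with all degrees even, so $|H|\in\{0,4,6,\dots\}$. The products are orthonormal. Each $H$ is an edge-disjoint union of cycles, and there are at most $(NT)^k$ cycles of length $2k$. Thus the squared $L^2$ distance between the two mixed likelihood ratios is at most
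\[
\sum_{|H|>2J}(4\sqrt{NT})^{-|H|}\le4^{-J}\sum_H(2\sqrt{NT})^{-|H|}\le4^{-J}\exp\Bigl(\sum_{k\ge2}4^{-k}\Bigr).
\]
The two laws of $Y$ are therefore within $2^{-J}$ in total variation.

In \eqref{linear}, given $x$, the statistic $W=\sum_{i,t}(\tY_{it}-z_0)/(\sigma\sqrt{NT})$ is asymptotically normal. Its limit has a fixed variance and mean $c_Fx/\sigma$, where $c_F=p(1-p)(F^{-1})''(p)/2\ne0$. Hence $\E(\sin W\mid x)\to c\sin(c_Fx/\sigma)$. It follows that
\[
2\liminf\dd(\sigma)\ge c/(\sigma J^2)-C\sigma^{-3}-2^{-J}.
\]
Take $J=\lceil2\log_2\sigma\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{appl}]
Fix $\sigma$ so that the error in Theorem \ref{main} is a small fraction of $\alpha$, and work in \eqref{linear}. All quantiles below have levels close enough to one, depending only on $\alpha$.

(i) Let $\Pi$ project onto the span of the columns of all matrices $X\cdot\delta$, which has dimension at most $d_xT$. For $\delta$ in a $1/(2B^2)$-net of the unit sphere, let $A_\delta$ be the polar factor of $X\cdot\delta$. Thus $\|A_\delta\|=1$, $\Pi A_\delta=A_\delta$, and $\langle A_\delta,X\cdot\delta\rangle=\|X\cdot\delta\|_*$. Put
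\[
\mathcal T(M)=\|\Pi M\|+\max_\delta|\langle A_\delta,M\rangle|,
\]
and let $q$ be a quantile of $\mathcal T(\sigma\varepsilon)$, which can be simulated. Theorem 1.1 of Vershynin (2011) implies that $\E\|\Pi\varepsilon\|\le C(\sqrt{\rank\Pi}+\sqrt T)$ for independent centered entries with bounded fifth moments. Also $\|A_\delta\|_F^2\le T$. Hence $q\le C_\alpha\sqrt T$.

The set $\mathcal C$ of all $b$ such that $\mathcal T(\tY-X\cdot b-M)\le q$ for some $M$ of rank at most $r$ has the required coverage. If $\delta$ is a difference of two of its points, then $\mathcal T(X\cdot\delta+M)\le2q$ for some $M$ of rank at most $2r$. Hence $\|\Pi M\|\le2q+B\sqrt{NT}|\delta|$. Using \eqref{nuc} and the net point closest to $\delta/|\delta|$, we obtain
\[
\frac{T\sqrt N|\delta|}{2B}\le2q+2r\bigl(2q+B\sqrt{NT}|\delta|\bigr).
\]
For large $T$ this gives $|\delta|\le C_\alpha/\sqrt{NT}$.

(ii) Choose $\omega$ so that $F'$ is holomorphic and bounded on $\cD$. Apply Theorem \ref{general} with $Q$ uniform on $\pm1$, $h(y,z)=yF'(z)/\sup_\cD|F'|$, and a small fixed $\lambda$. Hoeffding's inequality gives an interval of length $C_\alpha/\sqrt{NT}$ for $(NT)^{-1}\sum F'(Z_{it})$. Combine it with (i) by a union bound.

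(iii) Reject if $s_{k+1}(\tY-X\cdot b)>q'$ for all $b\in\mathcal C$, where $q'$ is a quantile of $\sigma\|\varepsilon\|$. Weyl's inequality gives the level. Let $v=\mathrm{Var}(\varepsilon_{it})$. The rows of $\varepsilon$ are independent and log-concave, so $\|\varepsilon'\varepsilon-NvI\|\le C\sqrt{NT}$ with probability $1-Ce^{-c\sqrt T}$ (Adamczak et al., 2011). Thus $q'^2\le\sigma^2Nv+C_\alpha\sqrt{NT}$.

Let $w$ be a unit vector in the span of the top $k+1$ right singular vectors of $\Gamma$, and put $u=(\Gamma+X\cdot(\beta-b))w$. When $\beta,b\in\mathcal C$, we have $|u|\ge s_{k+1}(\Gamma)-C_\alpha$. All such $u$ and $w$ lie in fixed spaces of bounded dimension. Hence, with the required probability and uniformly in $b$ and $w$,
\[
|u+\sigma\varepsilon w|^2\ge|u|^2-C_\alpha|u|+\sigma^2Nv-C_\alpha\sqrt{NT}.
\]
This exceeds $q'^2$ once $s_{k+1}(\Gamma)$ is a large enough multiple of $(NT)^{1/4}$.
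\end{proof}

\section{The pilot estimator}\label{appB}

\begin{proposition}\label{pilot}
Suppose Assumptions \ref{a1}--\ref{a3} hold and $N\ge T\ge C\log N$. There is an event $\mathcal E$, determined by stage one, with $\PP(\mathcal E)\ge1-C/N$ and the following properties. On $\mathcal E$, the final pair $(b,V)$ is a pilot with error $a\le a_0$. Moreover, on $\mathcal E$, for every unit vector $\vartheta$ there is $\gamma$ in the row space of $\Gamma$ with
\begin{equation}\label{close}
\|V\vartheta-\gamma\|_2\le0.01,\qquad\|\gamma\|_2\ge0.99 .
\end{equation}
Finally, $\E(a^4\mathbf 1_{\mathcal E})\le C/(NT)$.
\end{proposition}

\subsection{Auxiliary lemmas}

Let $K=\lceil6\log N/\log T\rceil$ and $n_k=|I_k|=\lfloor2^{k-K-1}N\rfloor$. Writing $N=T^x$, we have $n_0+1\ge(T/64)^x/4$. Hence every group size $n$ satisfies $n\ge\max(cT,\sqrt N)$, and therefore
\begin{equation}\label{logs}
\frac{\log N}n\le\frac{C\log T}{\sqrt{nT}}\le\frac{C\log T}T .
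\end{equation}

\begin{lemma}\label{groups}
With probability $1-CKe^{-cT}$, every group $I$, of size $n$, satisfies Assumptions \ref{a2} and \ref{a3} with $(n,2B)$ in place of $(N,B)$, and
\begin{equation}\label{extrap}
(\Gamma_i'w)^2\le\frac{2B}n\sum_{j\in I}(\Gamma_j'w)^2\qquad\text{for all }i\le N,\ w\in\R^T .
\end{equation}
\end{lemma}

\begin{proof}
Consider the average over $I$ of bounded terms in a Euclidean space of any dimension. Its distance from the average over all units has mean at most $C/\sqrt n$. By the bounded differences inequality for sampling without replacement, this distance exceeds a given small constant with probability at most $Ce^{-cn}$.

Apply this to $\alpha_i\alpha_i'$, where $\alpha/\sqrt N$ is an orthonormal basis of the column space of $\Gamma$. We obtain $n^{-1}\sum_{j\in I}u_j^2\ge|u|^2/(2N)$ on that space, which gives \eqref{extrap} and Assumption \ref{a3}. Next apply it to the $T\times T$ matrices $(X_{it,k}X_{is,l}/T)_{t,s}$, in Frobenius norm, and to their traces. The normalized squared distance in Assumption \ref{a2} is the trace of the average of $(X\cdot\delta)_i(X\cdot\delta)_i'/T$ minus its $2r$ largest eigenvalues. It therefore changes by at most $|\delta|^2/(2B)$.
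\end{proof}

From now on we condition on groups with these properties.

\begin{lemma}[Initial pilot]\label{init}
The $\cA^1$ cells of $I_0$ yield a pilot whose error is at most $C\eta_0$ with probability $1-N^{-2}$, where $\eta_0=\sqrt{\log T/T}$.
\end{lemma}

\begin{proof}
All matrices are restricted to the $n$ rows of $I_0$, and $\Theta$ is taken with $2B$ in place of $B$. The variables $4Y_{it}\mathbf 1\{(i,t)\in\cA^1\}$ are independent and bounded, with means $F(Z_{it})$. We use a standard consequence of Hoeffding's inequality and the union bound. With probability $1-N^{-4}$, least squares over a finite set $\mathcal S$ of candidate means has a total squared error of at most $C$ times the sum of the best squared error in $\mathcal S$, $\log|\mathcal S|$, and $\log N$. Since $F'\ge c$ on bounded sets, the same bound holds for the indices.

The indices generated by $\Theta$ have a $1/T$-net, in the maximum norm, of log-cardinality at most $Cn\log T$. For each $t$, let $(b^t,\Gamma^t)$ be the least squares fit over this net that omits column $t$. The omitted column contributes at most $Cn$ to the squared error, so $\|X\cdot b^t+\Gamma^t-Z\|_F^2\le CnT\eta_0^2$. Assumption \ref{a2} then gives $|b^t-\beta|\le C\eta_0$ and $\|\Gamma^t-\Gamma\|_F\le C\sqrt{nT}\eta_0$.

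Let $w$ be the projection of the $t$th coordinate vector on the row space of $\Gamma$. Then $|w|^2\le2B/T$, and $\Gamma w$ is column $t$ of $\Gamma$. The vector $\Gamma^tw$ has entries at most $(2B)^{3/2}$ and is within $C\sqrt n\eta_0$ of that column. Now fit column $t$, which is independent of $(b^t,\Gamma^t)$. Use a $1/n$-net of the vectors $(X_{it}'b^t+u_i)_i$, with $u$ in the column space of $\Gamma^t$ and $\max_i|u_i|\le(2B)^{3/2}$. This net has log-cardinality at most $C\log n$. By \eqref{logs}, the fitted column is within $C\sqrt n\eta_0$ of column $t$ of $Z$.

Choose $(b,\widetilde\Gamma)\in\Theta$ to minimize the largest distance between a column of $X\cdot b+\widetilde\Gamma$ and the corresponding fitted column. By the triangle inequality and Assumption \ref{a2}, $|b-\beta|\le C\eta_0$, and every column of $\widetilde\Gamma-\Gamma$ has norm at most $C\sqrt n\eta_0$. By \eqref{extrap}, each of the $N$ rows of the full matrix of effects equals $\Gamma'u$ for some $u\in\R^n$ with $|u|^2\le2B/n$. It is therefore within $C\eta_0$ of $\widetilde\Gamma'u$ in every coordinate. Let $V/\sqrt T$ be an orthonormal basis of the row space of $\widetilde\Gamma$.
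\end{proof}

\subsection{Updating the pilot}

In Step 3, the target takes the values $\pm y_0$ with probabilities $(1\pm2z/y_0+2z^2/y_0^2)/4$, and the value $0$ otherwise. For a large constant $y_0$ this is a $\lambda_0$-target. Its mean is $z$ and its variance is $\tau=y_0^2/2$.

\begin{lemma}[Update]\label{update}
Let $I$ be a group of size $n$ that has not yet been used. Fix a pilot whose error is at most a known number $\bar a\le2T^{-1/3}$, and put $\eta=(nT)^{-1/4}+T^{-1/12}\bar a$. With probability $1-CNe^{-cT}$, the transformed rows of $I$ yield a pilot that satisfies \eqref{close} and has error at most $C(\eta+\chi)$. Here $\chi\ge0$ is a random variable with $\E\chi^4\le Cn^{-2}$ and $\PP(\chi>C\sqrt{\log N/n})\le N^{-2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the transformed rows.} The labels in $I$ are independent of the pilot. By Hoeffding's inequality, each row meets the requirements of Proposition \ref{row} with probability $1-Ce^{-cT}$. We may therefore analyze the matrix $G$ obtained from the signs $S^*$, using ideal signs in rows that fail the requirements. Its rows are independent, and
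\[
G_{it}=Z_{it}+\xi^\circ_{it}+\Xi_{it},\qquad|\Xi_{it}|\le C(e_{it}^2+\|e_i\|_2^2),\qquad\|e_i\|_4\le\bar a .
\]
Here $\xi^\circ_{it}$ is the sum of two bounded terms. The first is the ideal mean of the output given the cell's label and candidates, minus $Z_{it}$; these terms are independent and centered. The second is a martingale difference given all labels and candidates. Thus the $\xi^\circ_{it}$ are uncorrelated. Applying the same decomposition to $(G_{it}-Z_{it})^2$ shows that their variances are $\tau+O(e_{it}^2+\|e_i\|_2^2)$.

We have $\max_t|e_{it}|\le T^{1/4}\bar a$ and $|\Xi_i|\le C\sqrt T\bar a^2\le C$. Put $H^0=\E\,\Xi$ and $\xi=G-Z-H^0$. By Azuma's inequality, the rows $\xi_i$ are centered sub-Gaussian vectors with a bounded constant. Moreover,
\[
\|H_i^0\|_4\le CT^{1/4}\bar a^2\le C\eta,\qquad\|\E\xi_i\xi_i'-\tau I\|\le C\sqrt T\bar a^2\le CT\eta^2 .
\]

For the rest of the proof, $\R^T$ and $\R^n$ carry their normalized inner products. An $n\times T$ matrix acts by $(Mw)_i=T^{-1}\sum_tM_{it}w_t$, with adjoint $M^*$. Operator and Hilbert--Schmidt norms refer to this action, and $\Gamma$ denotes the restriction to $I$. Let $\Pi$ project onto the column space of $\Gamma$. Bernstein's inequality and nets of the unit spheres give, with probability $1-Ce^{-T}$ and for all $\delta$,
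\begin{equation}\label{noise}
\begin{gathered}
\|\xi^*\xi-(\tau/T)I\|+\|H^{0*}\xi\|\le C\eta^2,\qquad\|\Pi\xi\|\le C\eta,\\
\|(X\cdot\delta)^*\xi\|+|\langle X\cdot\delta,\xi\rangle_{\rm HS}|\le C\eta|\delta| .
\end{gathered}
\end{equation}
Here we used $n^{-1/2}\le C\eta$. Let $\chi$ be the supremum of $\|\xi^*u\|_4$ over unit vectors $u$ in the range of $\Pi$. Each coordinate of $\xi^*u$ is sub-Gaussian at scale $n^{-1/2}$, and the range has dimension at most $r$. This gives the stated bounds on $\chi$.

\emph{Step 2: the slope.} Let $(b,P)$ minimize $\|(G-X\cdot b)(I-P)\|_{\rm HS}$ over $|b|\le B$ and projections $P$ of rank $r$. Put $\delta=\beta-b$, $D=(X\cdot\delta+\Gamma)(I-P)$, and $E=H^0+\xi$. Compare with $(\beta,P_0)$, where the range of $P_0$ contains the row space of $\Gamma$. This gives
\[
\|D\|_{\rm HS}^2+2\langle D,E\rangle_{\rm HS}\le\mathrm{tr}\{(P-P_0)E^*E\}\le C\eta^2 .
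\]
Assumption \ref{a2} gives $|\delta|\le C\|D\|_{\rm HS}$, and hence $\|\Gamma(I-P)\|_{\rm HS}\le C\|D\|_{\rm HS}$. By \eqref{noise}, $|\langle D,E\rangle_{\rm HS}|\le C\eta\|D\|_{\rm HS}$. It follows that $|\delta|\le C\eta$.

\emph{Step 3: the factors.} Let $H=X\cdot\delta+H^0$, so that $\max_i\|H_i\|_4\le C\eta$. Put $R=G-X\cdot b=\Gamma+H+\xi$. By \eqref{noise},
\[
\widehat\Sigma:=R^*R-(\tau/T)I=(\Gamma+H)^*(\Gamma+H)+\Gamma^*\xi+\xi^*\Gamma+W,\qquad\|W\|\le C\eta^2 .
\]
Hence, for some constant $C_1\ge1$ and all unit vectors $w$,
\begin{equation}\label{quad}
\tfrac12\|\Gamma w\|_2^2-C_1\eta^2\le\langle w,\widehat\Sigma w\rangle\le2\|\Gamma w\|_2^2+C_1\eta^2 .
\end{equation}
Let $w_1,\dots,w_d$ be the orthonormal eigenvectors of $\widehat\Sigma$ with eigenvalues $l_k^2>C_2\eta^2$, where $C_2\ge C_1$ is chosen below. By \eqref{quad}, $d\le r$ and $\|\Gamma w_k\|_2\le2l_k$. Also $\|\Gamma w\|_2\le2\sqrt{C_2}\eta$ for unit vectors $w$ orthogonal to all $w_k$.

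The eigenvector equation gives $w_k=f_k+x_k+x_k'$, where
\[
f_k=\frac{\Gamma^*Rw_k}{l_k^2},\qquad x_k=\frac{H^*(\Gamma+H)w_k+\xi^*\Gamma w_k}{l_k^2},\qquad x_k'=\frac{Ww_k}{l_k^2}.
\]
The vector $f_k$ lies in the row space of $\Gamma$. With constants that do not depend on $C_2$,
\[
\|x_k\|_2\le C\eta/l_k,\qquad\|x_k\|_4\le C(\eta+\chi)/l_k,\qquad\|x_k'\|_2\le C\eta^2/l_k^2 .
\]
Choose $C_2$ so large that $\|w_k-f_k\|_2\le0.01/\sqrt r$. By Assumption \ref{a3}, the entries of $f_k$ are then at most $2\sqrt B$ in absolute value. Let column $V_{\cdot k}$ of $V$ be $w_k$ truncated at $\pm2\sqrt B$. Truncation moves each entry closer to that of $f_k$. So $(b,V)$ is a pilot and satisfies \eqref{close}. Entrywise, $|V_{\cdot k}-f_k|\le|x_k|+\min(|x_k'|,4\sqrt B)$, which gives
\begin{equation}\label{clip}
\|V_{\cdot k}-f_k\|_4\le\|x_k\|_4+C\|x_k'\|_2^{1/2}\le C(\eta+\chi)/l_k .
\end{equation}

For any unit $i\le N$, put $\theta_k=\langle\Gamma_i,w_k\rangle$. By \eqref{extrap}, $|\theta_k|\le Cl_k$ and $\|\Gamma_i-\sum_k\theta_kw_k\|_2\le C\eta$. Hence $\|\Gamma_i-\sum_k\theta_kf_k\|_2\le C\eta$. This last vector lies in the row space of $\Gamma$, so all its entries are at most $C\eta$. Together with \eqref{clip} and Step 2, this gives $a(b,V)\le C(\eta+\chi)$.
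\end{proof}

\begin{proof}[Proof of Proposition \ref{pilot}]
Put $\bar a_k=T^{-1/3-k/24}+(\log T)(n_kT)^{-1/4}\le2T^{-1/3}$. By Lemma \ref{init}, the initial error is at most $\bar a_0$. Suppose that the error after round $k-1$ is at most $\bar a_{k-1}$. By Lemma \ref{update} and \eqref{logs}, with probability $1-CN^{-2}$ the error after round $k$ is at most
\[
CT^{-1/12}\bar a_{k-1}+C\sqrt{\log T}\,(n_kT)^{-1/4}\le\bar a_k .
\]
Let $\mathcal E$ be the event that Lemma \ref{groups} and all rounds succeed. The auxiliary randomness used to define $S^*$ is counted as part of stage one. In the last round, $n_K\ge N/3$ and $T^{-K/24}\le N^{-1/4}$, so $\eta\le C(NT)^{-1/4}$. Hence $\E(a^4\mathbf 1_{\mathcal E})\le C(\eta^4+N^{-2})\le C/(NT)$.
\end{proof}

\section{A Bernoulli factory for heterogeneous observations}\label{appC}

Put $\bar\vartheta=\sqrt{10}(2B_1+1)$ and $L=B_1(\bar\vartheta+2)+1$.

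\begin{proposition}\label{row}
Under Assumption \ref{a1}, there are constants $c_0,\pi_0,a_0\in(0,1)$ and an algorithm with the following property. The algorithm is given
\begin{itemize}
\item offsets $o_t\in\R$ and vectors $v_t\in\R^d$, $d\le r$, with $|o_t|,|v_t|\le B_1$;
\item disjoint sets $\cA,\cO\subset\{1,\dots,T\}$ with $T^{-1}\sum_{t\in\cA}v_tv_t'\succeq I/10$ and $|\cO|\le\pi_0T$;
\item admissible functions $g_t$ on $\cD$, and independent $Y_t\sim\mathrm{Bernoulli}(F(z_t))$ for $t\in\cA\cup\cO$.
\end{itemize}
It returns signs $(S_t)_{t\in\cO}$. Suppose that $|z_t|\le B_1$ and $z_t=o_t+v_t'\theta+e_t$ for all $t\le T$, where $\theta$ and $e$ are unknown and $\|e\|_2\le a_0$. Then there are signs $S_t^*$, adapted to a filtration $(\mathcal F_t)$ on an extended probability space, such that $\PP(S\ne S^*)\le Ce^{-cT}$ and
\[
\bigl|\E(S_t^*\mid\mathcal F_{t-1})-c_0g_t(z_t)\bigr|\le C(e_t^2+\|e\|_2^2),\qquad t\in\cO .
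\]
\end{proposition}

We use Theorem 2 and Proposition 21 of Nacu and Peres (2005). They state that if $f$ is real analytic on a closed interval in $(0,1)$, with values in $(0,1)$, then a Bernoulli$(f(p))$ variable can be generated exactly from i.i.d.\ Bernoulli$(p)$ variables. The number of variables used has an exponential tail, uniformly over $p$ in the interval.

Write $\bar e=\|e\|_2$ and $\tilde z_t=o_t+v_t'\theta$. The hypotheses imply $|\theta|\le\bar\vartheta$. We may assume that $T$ is large. Constants are chosen in the following order: $\rho_0$, then $(c_1,p)$, then $\rho$, and finally $(a_0,\pi_0)$. If $d=0$, the functions passed to \Eval\ below are constants and no coins are needed.

\subsection{Blocks}

Partition the range of $(o_t,v_t)$ into $J=J(\rho)$ sets of diameter at most $\rho$. This divides $\cA$ into strata. Discard the strata with fewer than $T/(20JB_1^2)$ periods, which lowers the Gram matrix by at most $I/20$. Form $2m$ disjoint \emph{blocks}, with $m=\lfloor T/(40JB_1^2)\rfloor$, each containing one period from every remaining stratum. Let $\mathsf A_b$ denote the average over block $b$, with weights proportional to the sizes of the strata. For small $\rho$ we have $\mathsf A_b[v_tv_t']\succeq I/40$. Define
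\[
\Psi_b(\vartheta)=\mathsf A_b[v_tF(o_t+v_t'\vartheta)],
\]
and let $\Psi$ be the mean of $\Psi_b$ over the first $m$ blocks. These maps are strictly monotone on $\R^d$, with Jacobians at least $cI$ on the ball $|\vartheta|\le\bar\vartheta$. They are holomorphic and bounded on a fixed complex neighborhood of that ball, where $\Psi_b-\Psi=O(\rho)$.

Let $\hat s$ be the point of $\{\Psi(\vartheta):|\vartheta|\le\bar\vartheta\}$ closest to the mean of $\mathsf A_b[v_tY_t]$ over the first $m$ blocks. By the inverse function theorem, $\Psi$ has a holomorphic inverse $\vartheta(s)$, with bounded derivative, on the polydisc $\mathcal P$ of radius $\rho_0$ around $\hat s$. Here $\rho_0\le1$ does not depend on $\rho$. We take $\rho_0$ so small that on $\mathcal P$ the functions $\zeta_t(s)=o_t+v_t'\vartheta(s)$ satisfy $|\mathrm{Re}\,\zeta_t|\le L-1$, $|\mathrm{Im}\,\zeta_t|\le\omega/2$, and $|F'(\zeta_t)|\ge c$.

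Put $s^*=\Psi(\theta)$. For small $a_0$, Hoeffding's inequality gives $|\hat s-s^*|\le\rho_0/16$ with probability $1-Ce^{-cT}$, and then $\vartheta(s^*)=\theta$. We condition on the first $m$ blocks and assume that this bound holds. If it fails, let the $S_t^*$ be independent with means $c_0g_t(z_t)$.

\subsection{Two recursive procedures}

Let $\kappa=1/(2B_1)$ and $\kappa_0=(3/4)^d$.

\paragraph{\Eval$(g)$.} The input is an admissible function on $\mathcal P$. Expand $g(s)=\sum_\nu g_\nu x^\nu$ in powers of $x=4(s-\hat s)/\rho_0$. Cauchy's estimates give $|g_\nu|\le4^{-|\nu|}$, where $|\nu|=\sum_j\nu_j$. Draw the multi-index $\nu$ with probability $\kappa_04^{-|\nu|}$. Return the product of a sign with mean $4^{|\nu|}g_\nu$ and, for each $j\le d$, of $\nu_j$ signs generated as follows.

Mix the output of \Coin$(j)$ equally with a sign of mean $-\kappa\hat s_j$. Feed repeated draws of this mixture to the Nacu--Peres algorithm for the fixed map of means $u\mapsto8u/(\kappa\rho_0)$, $|u|\le\kappa\rho_0/16$.

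Suppose the calls to \Coin$(j)$ returned independent signs with means $\kappa s_j$, where $\max_j|s_j-\hat s_j|\le\rho_0/8$. Then the generated signs would have means $x_j$, and \Eval$(g)$ would have mean $\kappa_0g(s)$. The number $R_0$ of its direct calls to \Coin\ would satisfy $\PP(R_0>k)\le Ce^{-ck}$, with constants that do not depend on $\rho$ or $g$.

\paragraph{\Coin$(j)$.} Let $\cB$ be the set of unused blocks among the last $m$. If $|\cB|\le m/2$, abort. Otherwise remove a uniformly chosen block $b$ from $\cB$, draw $t\in b$ with the weights of $\mathsf A_b$, and read $Y_t$. Put
\[
\Phi(s)=s+D_b(s)\{v_tY_t-\Psi_b(\vartheta(s))\},\qquad D_b(s)=\nabla\Psi(\vartheta(s))\,\nabla\Psi_b(\vartheta(s))^{-1}.
\]
With probability $1/2$, return a sign with mean $v_{tj}Y_t/B_1$. With probability $p\le1/2$, return \Eval$(g)$ for $g=\kappa(\Phi_j-v_{tj}Y_t)/(p\kappa_0)$. Otherwise return a fair sign.

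Since $s=\Psi(\vartheta(s))$, we have $\Phi-v_tY_t=O(\rho)$ on $\mathcal P$. So $g$ is admissible once $\rho$ is small relative to $p$. If $Y_t$ had mean $F(\tilde z_t)$, then the mean of $\Phi(s)$ given $b$ would be $\bar\Phi_b(s)=s+D_b(s)\{\Psi_b(\theta)-\Psi_b(\vartheta(s))\}$. For every block,
\begin{equation}\label{orth}
\bar\Phi_b(s^*)=s^*,\qquad\nabla\bar\Phi_b(s^*)=0 .
\end{equation}

\subsection{Analysis of the procedures}

Put $\mu_b=D_b(s^*)\mathsf A_b[v_t\{F(z_t)-F(\tilde z_t)\}]$, and let $\bar\mu(\cB)$ be the mean of $\mu_b$ over $\cB$. Since $|\cB|\ge cT$ at all times, the mean of $\mathsf A_b[e_t^2]$ over $\cB$ is at most $C\bar e^2$. In particular $|\bar\mu(\cB)|\le C\bar e$.

For the analysis we extend the algorithm: instead of aborting, \Coin$(j)$ returns an artificial sign. We compare two probability measures.
\begin{itemize}
\item Under $\PP$, $Y_t$ has mean $F(z_t)$ and an artificial sign has mean $\kappa\{s_j^*+\bar\mu_j(\cB)\}$.
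\item Under $\PP_0$, $Y_t$ has mean $F(\tilde z_t)$ and an artificial sign has mean $\kappa s_j^*$.
\end{itemize}
Each call to \Coin\ starts with exactly one \emph{reading}, either of a fresh $Y_t$ or of an artificial sign. Let $1+\ell$ be the likelihood ratio of that reading. Then $\ell$ has $\PP_0$-mean zero given the past and the choice of $(b,t)$. Given the past before the call, $\E_0\ell^2\le C\bar e^2$.

For a call started with unused set $\cB$, let $W$ be its output and $\cB'$ the unused set when it ends. Let $R$ be its number of readings and $\Sigma$ the sum of their values of $\ell$, in both cases including all recursive calls.

\begin{lemma}\label{exact}
There are constants $c_1,p>0$, not depending on $\rho$, such that the following hold under $\PP_0$ for every $\cB$.
\begin{itemize}
\item[(i)] $\E_0W=\kappa s_j^*$ for \Coin$(j)$, and $\E_0W=\kappa_0g(s^*)$ for \Eval$(g)$.
\item[(ii)] $\E_0e^{c_1R}\le e^{c_1}(1+p)$ for \Coin, and $\E_0e^{c_1R}\le2$ for \Eval.
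\item[(iii)] $\E_0\{\bar\mu(\cB')\mid W\}=\bar\mu(\cB)$ for both procedures.
\item[(iv)] $\E_0(W\Sigma)=\kappa\bar\mu_j(\cB)$ for \Coin$(j)$, and $\E_0(W\Sigma)=\kappa_0\nabla g(s^*)'\bar\mu(\cB)$ for \Eval$(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $|\cB|$. The claims for \Coin\ are immediate when it returns an artificial sign.

\emph{\Coin\ at $\cB$, given \Eval\ at smaller sets.} Given $(b,t,Y_t)$, the output has mean $\kappa\Phi_j(s^*)$. By \eqref{orth}, its mean given $b$ is $\kappa s_j^*$. This proves (i) and shows that $W$ is independent of $b$. Claim (ii) holds because there is one reading and, with probability $p$, one call to \Eval.

Claim (iii) for the inner call gives $\E_0\{\bar\mu(\cB')\mid b,W\}=\bar\mu(\cB\setminus\{b\})$. Since $b$ is uniform given $W$, averaging over $b$ gives (iii).

For (iv), the first reading contributes $\kappa\E_0\{\Phi_j(s^*)\ell\}=\kappa\bar\mu_j(\cB)$, because $\E_0(Y_t\ell\mid t)=F(z_t)-F(\tilde z_t)$. Given $b$, the inner call contributes $\kappa\nabla\bar\Phi_{b,j}(s^*)'\bar\mu(\cB\setminus\{b\})$, which is zero by \eqref{orth}.

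\emph{\Eval\ at $\cB$, given \Coin\ at $\cB$ and its subsets.} Let the $k$th direct call to \Coin\ have argument $j_k$, initial set $\cB_k$, output $W_k$, and sum $\Sigma_k$. Let $\cH_k$ be generated by $W_1,\dots,W_k$ and the random numbers of \Eval\ itself. Whatever happened inside the earlier calls, $W_k$ has mean $\kappa s^*_{j_k}$. So \Eval\ is fed independent signs with the correct means, which proves (i).

Each value of $W_k$ has probability at least $1/4$. Given this value and the past, the exponential moment of the number of readings in call $k$ is therefore at most $y=1+4\{e^{c_1}(1+p)-1\}$. Generate the values $W_k$ first and the interiors of the calls afterwards. This gives $\E_0e^{c_1R}\le\E_0y^{R_0}$, which is at most $2$ for small $c_1$ and $p$. This proves (ii).

Given $\cH_{k-1}$, the sign $W_k$ is independent of $\cB_k$. Hence (iii) for \Coin\ and induction on $k$ give
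\begin{equation}\label{mart}
\E_0\{\bar\mu(\cB_k)\mid\cH_{k-1}\}=\bar\mu(\cB),
\end{equation}
where $\cB_k=\cB'$ for $k>R_0$. Letting $k\to\infty$ proves (iii).

The mean of $W$ given everything up to the end of call $k$ is
\[
\E_0(W\mid\cH_k)=\E_0(W\mid\cH_{k-1})+\iota_k(W_k-\kappa s^*_{j_k}),
\]
where $\iota_k$ is $\cH_{k-1}$-measurable and $|\iota_k|\le\mathbf 1\{k\le R_0\}$. By optional stopping, $\Sigma_k$ has mean zero given the past. So (iv) for \Coin\ and \eqref{mart} yield
\[
\E_0(W\Sigma)=\kappa\sum_k\E_0\{\iota_k\bar\mu_{j_k}(\cB_k)\}=\kappa\sum_k\E_0\{\iota_k\bar\mu_{j_k}(\cB)\}.
\]
The sums converge absolutely by (ii). Now feed \Eval\ with independent signs of means $\kappa s_j$, and differentiate its mean $\kappa_0g(s)$ at $s^*$ in the direction $\bar\mu(\cB)$. The exponential tail of $R_0$ allows differentiation under the expectation. The score of $W_k$ is $\kappa\bar\mu_{j_k}(\cB)(W_k-\kappa s^*_{j_k})/\{1-(\kappa s^*_{j_k})^2\}$, so the derivative equals the last sum. This proves (iv).
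\end{proof}

\begin{lemma}\label{second}
If $a_0$ is small enough, then under $\PP$ every call to \Eval$(g)$ satisfies $\PP(R>k)\le2e^{-c_1k/4}$ and
\[
\bigl|\E W-\kappa_0\{g(s^*)+\nabla g(s^*)'\bar\mu(\cB)\}\bigr|\le C\bar e^2 .
\]
\end{lemma}

\begin{proof}
Number the readings in the order in which they occur, and put $\Lambda_k=\prod_{i\le\min(k,R)}(1+\ell_i)$. Then $\E_0\Lambda_k=1$ and $\E_0\Lambda_k^2\le(1+C\bar e^2)^k$. Since $\PP(R>k)=\E_0(\Lambda_k\mathbf 1\{R>k\})$, the tail bound follows from the Cauchy--Schwarz inequality and Lemma \ref{exact}(ii). In particular the call terminates, and $\E W=\E_0(W\Lambda_R)$.

Next, $\Lambda_R-1-\Sigma=\sum_{i\le R}(\Lambda_{i-1}-1)\ell_i$. The event $\{R\ge i\}$ is determined before the block for reading $i$ is chosen. Therefore
\[
\E_0|\Lambda_R-1-\Sigma|\le C\bar e\sum_{i\ge1}\{(1+C\bar e^2)^i-1\}^{1/2}\,\PP_0(R\ge i)^{1/2}\le C\bar e^2 .
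\]
Parts (i) and (iv) of Lemma \ref{exact} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{row}]
For each $t\in\cO$ in turn, read $Y_t$ and let $S_t$ be the output of \Eval$(\psi_t)$, where
\[
\psi_t(s)=\frac{c_0}{\kappa_0}\Bigl[g_t(\zeta)+\frac{g_t'(\zeta)}{F'(\zeta)}\{Y_t-F(\zeta)\}\Bigr],\qquad\zeta=\zeta_t(s).
\]
For small $c_0$, the function $\psi_t$ is admissible on $\mathcal P$. Let $S_t^*$ be the output of the extended algorithm, and let $\mathcal F_t$ be its history up to the end of this call.

The outcome $Y_t$ is independent of $\mathcal F_{t-1}$. Let $\bar\psi_t$ be $\psi_t$ with $Y_t$ replaced by $F(z_t)$. Since $\zeta_t(s^*)=\tilde z_t=z_t-e_t$, Taylor's theorem gives $\kappa_0\bar\psi_t(s^*)=c_0g_t(z_t)+O(e_t^2)$. Direct differentiation gives
\[
\kappa_0\nabla\bar\psi_t(s^*)=c_0\,(g_t'/F')'(\tilde z_t)\,\{F(z_t)-F(\tilde z_t)\}\,\nabla\zeta_t(s^*)=O(|e_t|).
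\]
By Lemma \ref{second},
\[
\E(S_t^*\mid\mathcal F_{t-1})=c_0g_t(z_t)+O(e_t^2+|e_t|\bar e+\bar e^2),
\]
which is the required bound.

Finally, $S=S^*$ unless the total number of readings reaches $m/2$. There are at most $\pi_0T$ top-level calls. By Lemma \ref{second}, each satisfies $\E(e^{c_1R/8}\mid\text{past})\le C$. The probability of an abort is thus at most $C^{\pi_0T}e^{-c_1m/16}$. Since $m\ge cT$, this is exponentially small in $T$ when $\pi_0$ is small enough.
\end{proof}

\end{document}
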